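\documentclass[reqno]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cu}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ii}{\mathrm i}
\newcommand{\ep}{\epsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\An}{\mathcal A}
\newcommand{\BB}{\mathcal B}
\newcommand{\UU}{\mathcal U}

\begin{document}

\title[Point vortex dynamics for the compressible Euler equations]
{Point vortex dynamics for the compressible Euler equations
with finite Mach number in the cores}
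\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every collision-free solution of the Helmholtz--Kirchhoff point vortex system on a
compact time interval is shown to be a limit of shock-free solutions of the barotropic
Euler equations in $\R^2$. The core radius $\delta$ and the Mach number $\ep$ need only
satisfy $\ep\le M_0\delta$, so the cores may stay compressible in the limit.
We first invert the acoustic operator and the linearized vortex operator, uniformly in
both parameters, in spaces of functions holomorphic in time. An exact solution then
follows from the contraction principle. No stability property of the compressible cores
is used.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with concentrated vortices in the two-dimensional barotropic
Euler equations
\begin{equation}\label{euler}
\partial_t\rho+\dv(\rho u)=0,\qquad
\partial_tu+u\cdot\nabla u+\frac{\nabla P(\rho)}{\ep^2\rho}=0,\qquad x\in\R^2 .
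\end{equation}
Here $\rho$ is the density, $u$ the velocity and $\ep>0$ the Mach number. The pressure
law $P$ is real analytic near $\rho=1$, with $P'(1)=1$. Polytropic and isothermal gases
and the shallow water equations are included. We write
$h(\rho)=\int_1^\rho P'(\tau)\tau^{-1}d\tau$ for the enthalpy and $\varrho$ for its local
inverse, so that $\varrho(0)=\varrho'(0)=1$.

Let $x^\perp=(-x_2,x_1)$ and $K(x)=x^\perp/(2\pi\,x\cdot x)$. Suppose that the vorticity
$\cu u=\partial_1u_2-\partial_2u_1$ is carried by $N\ge2$ cores of radius $\delta$, with
circulations $\gamma_1,\dots,\gamma_N\in\R\setminus\{0\}$. Formally, as $\ep$ and $\delta$
tend to zero, the centers obey the Helmholtz--Kirchhoff system
\begin{equation}\label{HK}
\frac{dZ_i}{dt}=F_i(Z):=\sum_{j\ne i}\gamma_jK(Z_i-Z_j),\qquad i=1,\dots,N .
\end{equation}
The velocity in a core has size $1/\delta$. The Mach number seen by the core is therefore
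\[
M=\ep/\delta .
\]
For given vortices in a given gas, $M$ does not change when the vortices are moved apart.
Our aim is to justify \eqref{HK} for \eqref{euler} without requiring $M\to0$.

We first describe the cores. Fix a smooth, radial, non-increasing function $W=W(r)$ on
$\R^2$ such that
\[
W \text{ is constant for } r\le r_0,\qquad W=0 \text{ for } r\ge1,\qquad \int_{\R^2}W=1,
\]
where $0<r_0<1$. For small $M$, the relations
\begin{equation}\label{profile}
\omega_i=\frac{\gamma_iW\rho_i}{\int W\rho_i},\qquad v_i=K*\omega_i,\qquad
h(\rho_i(r))=-M^2\int_r^\infty|v_i(r')|^2\,\frac{dr'}{r'}
\end{equation}
determine a steady circular solution $(\rho_i,v_i)$ of \eqref{euler} with Mach number $M$
and circulation $\gamma_i$; see Lemma \ref{Lcirc}. We prove the following result.

\begin{thm}\label{main}
Let $s\ge3$ be an integer, let $0<\nu<1$ and $T>0$, and let $Z$ be a collision-free
solution of \eqref{HK} on $[0,T]$. There are positive constants $M_0$, $\delta_0$ and $C$
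with the following property. Whenever
\[
0<\delta\le\delta_0,\qquad 0<\ep\le M_0\delta,
\]
there exist a solution $(\rho,u)\in C^{s-2}([0,T]\times\R^2)$ of \eqref{euler} and curves
$z_i$ with $z_i(0)=Z_i(0)$ such that, for all $t\in[0,T]$ and $x\in\R^2$,
\begin{gather}
\|z_i-Z_i\|_{C^1([0,T])}\le C\delta^\nu,\label{m1}\\
\operatorname{supp}\cu u(t)\subset\bigcup_iB(z_i(t),2\delta),\qquad
\int_{B(z_i(t),2\delta)}\cu u(t)\,dx=\gamma_i,\label{m2}\\
\Big|u(t,x)-\frac1\delta\sum_iv_i\Big(\frac{x-z_i(t)}\delta\Big)\Big|\le C\delta^\nu,
\label{m3}\\
\Big|\rho(t,x)-1-\sum_i(\rho_i-1)\Big(\frac{x-z_i(t)}\delta\Big)\Big|\le C\ep\delta^\nu,
\label{m4}\\
\Big|\delta^2\cu u(t,x)-\sum_i\omega_i\Big(\frac{x-z_i(t)}\delta\Big)\Big|
\le C\delta^{1+\nu}.\label{m5}
\end{gather}
In particular, as $\delta\to0$, the vorticity converges weakly to the sum of the point
masses $\gamma_i$ at $Z_i(t)$. Away from these points, $(\rho,u)$ converges uniformly to
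$\big(1,\sum_i\gamma_iK(x-Z_i(t))\big)$.
\end{thm}

Let us explain the difficulties and the method. The interval $[0,T]$ contains about
$\delta^{-2}$ turnover times of a core, and the equations must remain free of shocks
throughout. Moreover, compressible vortices need not be stable. Broadbent and Moore
\cite{BM} found that the Rankine vortex is destabilized by the sound it emits; see also
Ford \cite{Fo}. In our units the growth rate is of order $M^4\delta^{-2}$, which is
unbounded once $\ep\gg\delta^{3/2}$. An instability of this kind would overwhelm the error
of any approximate solution of finite order in $\delta$.

For this reason we do not solve a Cauchy problem. We look for a solution which, in
suitable moving coordinates, is holomorphic in $t$ on a thin domain $D\supset[0,T]$ with
one highest and one lowest point. Along each of the two boundary arcs joining these points
the acoustic equation is elliptic, and the oscillations of a core are exponentially damped
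in one of the two directions. Both linear operators then have right inverses that lose no
derivatives and are bounded uniformly in $\ep$ and $\delta$. Two further points are
needed. The shape of $D$ is chosen so that ellipticity survives the large change of
coordinates required for arbitrary $T$. In addition, conservation of mass is used to
rewrite the equation for the level curves of the potential vorticity without loss of a
radial derivative.

Several ingredients come from elsewhere. Integration along descending paths in complex
time is classical for singularly perturbed ordinary differential equations
\cite{Wa,CRSS}. The positivity that we use for the acoustic operator is of the kind that
appears in Wick rotation; compare \cite{KS}. Estimating a variable-coefficient acoustic
system uniformly in $\ep$, separately from the vorticity, is the strategy of M\'etivier
and Schochet \cite{MS}, Alazard \cite{Al}, and Jiang, Ju, Li and Xin \cite{JJLX}. Smooth
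vortices were described through their level curves by Castro, C\'ordoba and
G\'omez-Serrano \cite{CCG}. The translation modes are removed by adjusting the centers, as
in the gluing method \cite{DPMW}.

\begin{rem}
The theorem can be read at a fixed speed of sound. Put $L=1/\delta$ and use the variables
$x/\delta$, $t/(\ep\delta)$ and $\ep u$. For each $M\le M_0$ and all large $L$, we obtain a
classical solution of \eqref{euler} with $\ep=1$ on the time interval $[0,TL^2/M]$. It
consists of $N$ vortices of unit size and circulations $M\gamma_i$, centered at
$LZ_i(Mt/L^2)+O(L^{1-\nu})$.
\end{rem}

\begin{rem}
The power of $\delta$ in the condition $\ep\le M_0\delta$ cannot be lowered for cores of
this type. A steady circular vortex of radius $\delta$ and circulation $\gamma_i$ has
$h(\rho)=-\gamma_i^2\ep^2/(8\pi^2\delta^2)$ on its edge. For a polytropic gas with exponent
larger than one, $h$ is bounded below, and this forces $\ep\le C\delta$.
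\end{rem}

\begin{rem}
Theorem \ref{main} is an existence result. The initial data are produced by the
construction, and nothing is claimed about arbitrary concentrated data. The constant $M_0$
is small and may depend on $P$, $W$, $\gamma_i$, $Z$, $T$, $s$ and $\nu$. No symmetry, sign
or stability condition is imposed on the point vortex motion.
\end{rem}

We now recall earlier work. For the incompressible Euler equations, \eqref{HK} was
justified by Marchioro and Pulvirenti \cite{MP}. D\'avila, del Pino, Musso and Wei
\cite{DPMW} constructed smooth solutions that follow any collision-free orbit, with a
precise description of the cores. Theorem \ref{main} is a compressible counterpart of
their result in the whole plane. Gallay \cite{Ga} treated weakly viscous incompressible
flows. For the Gross--Pitaevskii equation, whose vortices also have a Mach number of order
one in the core, the law was derived by Colliander and Jerrard \cite{CJ} and by Lin and
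Xin \cite{LX}. Their arguments use the energy minimizing character of quantized vortices.

For \eqref{euler}, the low Mach number limit with a fixed vorticity scale goes back to
Klainerman and Majda \cite{KM} and Ukai \cite{Uk}. Rougher planar data were considered by
Dutrifoy and Hmidi \cite{DH} and by Hmidi and Sulaiman \cite{HS}. For general smooth data
of unit size this theory gives a lifespan of order at least $\log\log(1/\ep)$; see the
discussion in \cite{HS}. Covering $\delta^{-2}$ turnover times in this way requires a
doubly exponentially small Mach number. Concentrated compressible vortices have been
studied by formal expansions and by numerical methods. We refer to \cite{BEY,MoP,CK} for
steady configurations and to Llewellyn Smith, Chu and Hu \cite{LCH} for unsteady ones. We
know of no earlier proof that general solutions of \eqref{HK} arise from \eqref{euler} with
$M$ fixed.

Section 2 sets up the coordinates and the function spaces and states the two linear
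results. Section 3 proves them and estimates the nonlinear terms. Section 4 contains the
fixed point argument and the proof of Theorem \ref{main}.

\section{Preliminary}

The letters $C$ and $c$ denote positive constants that depend only on $P$, $W$,
$\gamma_i$, $Z$, $T$, $s$ and $\nu$. The parameters $M$ and $\delta$ are always small, and
we set
\[
\eta=\delta^{1+\nu},\qquad \Theta=M+\delta^\nu+\delta^{1-\nu},\qquad
\dot f=\delta^2\partial_tf .
\]
The product $x\cdot x'$ is bilinear on $\C^2$, while $\langle\cdot,\cdot\rangle$ is the
Hermitian product of $L^2(\R^2)$. We write $\nabla^\perp=(-\partial_2,\partial_1)$, and
$\nabla X$ is the Jacobian matrix of a map $X$. Let
\[
y_i=Z_i(0)/\delta,\qquad \ell(y)=1+\min_i|y-y_i| .
\]
Near $y_i$ we use polar coordinates $(r,\theta)$ centered at $y_i$, and we put
\[
\BB_i=\{r<2\},\qquad \An_i=\{r\in I\},\qquad I=(r_0/2,2).
\]
In a term attached to the $i$th core, radial functions such as $W$ are centered at $y_i$.
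We also write
\[
v=K*W=r\Omega(r)e_\theta,\qquad \Omega(r)=r^{-2}\int_0^rW(r')r'dr'>0 .
\]

Our basic space is $Y=\dot H^\nu(\R^2)\cap\dot H^s(\R^2)$, where $\dot H^\nu$ is realized
as a subspace of $L^{2/(1-\nu)}$. Functions may be complex and vector valued.

\begin{lem}\label{LY}
The following statements hold with constants independent of $\delta$.
\begin{itemize}
\item[(i)] $Y$ is a Banach algebra. It embeds in $C_b^{s-2}$ and, by restriction, in
$H^s(\BB_i)$.
\item[(ii)] The operator $\nabla\Delta^{-1}$ maps $H^s$ functions supported in $\BB_i$
boundedly into $Y$.
\item[(iii)] If $g$ is constant outside a fixed ball, then
$\|g(\delta\,\cdot)f\|_Y\le C\|g\|_{C^s}\|f\|_Y$.
\item[(iv)] If $|\nabla^kf|\le C\ell^{-1-k}$ for $k\le s$, then $\|f\|_Y\le C$. If
\begin{equation}\label{class}
|\nabla^kf|\le C\delta^2(1+\delta\ell)^{-1}\ell^{-k}\qquad\text{for }k\le s,
\end{equation}
then $\|f\|_Y\le C\eta$.
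\end{itemize}
\end{lem}

\begin{proof}
Since $\nu<1<s-1$, we have $\|(1+|k|)^{s-2}\hat f(k)\|_{L^1}\le C\|f\|_Y$. Together with
the product estimate
$\|fg\|_{\dot H^a}\le C(\|f\|_\infty\|g\|_{\dot H^a}+\|g\|_\infty\|f\|_{\dot H^a})$, $a>0$,
this gives (i). Part (ii) holds because $\hat f$ is bounded and $|k|^{\nu-1}$ is locally
square integrable.

For (iii) we may assume that $g$ has compact support. Multiplication by $g$ is bounded on
$\dot H^\nu$, and its norm is invariant under dilations. The $\dot H^s$ norm is handled by
the product estimate, since
$\|g(\delta\,\cdot)\|_{\dot H^s}=\delta^{s-1}\|g\|_{\dot H^s}$.

For (iv), split $f$ smoothly into pieces $f_R$ supported where $\ell\sim R$, with $R\ge1$
dyadic. Under \eqref{class},
$\|f_R\|_{\dot H^a}\le C\delta^2(1+\delta R)^{-1}R^{1-a}$ for $0\le a\le s$. For $a=\nu$ and
$a=s$ the sum over $R$ is at most $C\delta^{1+\nu}$. The first assertion is proved in the
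same way.
\end{proof}

\begin{lem}\label{Lcirc}
For small $M$, the system \eqref{profile} has a smooth radial solution. Put
\[
Q_i=\omega_i/\rho_i,\qquad H_i=h(\rho_i)/M^2,\qquad b_i=-H_i-\tfrac12v_i\cdot v_i .
\]
Then $Q_i$ is a constant multiple of $W$. The functions $\rho_i-1$, $Q_i-\gamma_iW$ and
$v_i-\gamma_iv$ are $O(M^2)$ in every $C^k$. We have $\nabla b_i=\omega_iv_i^\perp$, and
for $|x|\ge1$,
\begin{equation}\label{outside}
v_i=\gamma_iK(x),\qquad H_i=-\frac{\gamma_i^2}{8\pi^2\,x\cdot x},\qquad
\rho_i=\varrho(M^2H_i),\qquad b_i=0 .
\end{equation}
\end{lem}

\begin{proof}
Write $v_i=r\Omega_ie_\theta$ and use the variable $\tau=r^2$. Then
\[
\Omega_i(\tau)=\frac12\int_0^1\omega_i(\tau\tau')\,d\tau',\qquad
H_i(\tau)=-\frac{\gamma_i^2}{8\pi^2}-\frac12\int_\tau^1\Omega_i(\tau')^2\,d\tau' .
\]
For small $M$ the map $\rho_i\mapsto\varrho(M^2H_i)$ is a contraction of the set
$\|\rho_i-1\|_{C^0[0,1]}\le1/2$. It gains one derivative, which gives smoothness and the
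$C^k$ bounds. Finally $\partial_rb_i=-r\Omega_i\omega_i$ and $v_i^\perp=-r\Omega_ie_r$.
\end{proof}

From now on lengths are measured in units of $\delta$ and velocities in units of
$1/\delta$. The system \eqref{euler} becomes
\begin{equation}\label{scaled}
\dot\rho+\dv(\rho u)=0,\qquad \dot u+u\cdot\nabla u+\nabla H=0,\qquad \rho=\varrho(M^2H).
\end{equation}
We shall solve it in moving coordinates $x=X(t,y)$. Put
\[
J_X=\det\nabla X,\qquad A_X=J_X(\nabla X)^{-1},\qquad G_X=A_X(\nabla X)^{-\top}.
\]
The Piola identities state that
\begin{equation}\label{piola}
\dv(A_Xe)=0\quad\text{for constant vectors }e,\qquad \dot J_X=\dv(A_X\dot X).
\end{equation}
They are algebraic and hold for complex $X$ as well. Given $X$, a vector field $a$ and a
function $b$, we define
\begin{equation}\label{defs}
\begin{gathered}
U=(\nabla X)^{-\top}a,\qquad H=U\cdot\dot X-\tfrac12U\cdot U-b,\qquad
\rho=\varrho(M^2H),\\
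n=\rho J_X,\qquad q=\rho A_X(U-\dot X).
\end{gathered}
\end{equation}

\begin{lem}\label{Lpull}
Let $X\in C^2$ and $a,b\in C^1$ be real, and let each $X(t,\cdot)$ be a diffeomorphism of
$\R^2$. Suppose that, for some function $Q$,
\begin{equation}\label{pulled}
\dot n+\dv q=0,\qquad \cu a=Qn,\qquad \dot a-\nabla b+Qq^\perp=0 .
\end{equation}
Then $(\rho,U)\circ X^{-1}$ solves \eqref{scaled}, and its vorticity is
$(Q\rho)\circ X^{-1}$.
\end{lem}

\begin{proof}
Let $u=U\circ X^{-1}$ and $\tau=t/\delta^2$. By \eqref{piola}, the first equation in
\eqref{pulled} is the continuity equation multiplied by $J_X$. The form
$a\cdot dy+b\,d\tau$ is the pull-back of
$\vartheta=u\cdot dx-(H+|u|^2/2)\,d\tau$. Hence $\cu a=J_X(\cu u)\circ X$.

Contract $d\vartheta$ with $\partial_\tau+u\cdot\nabla_x$ and restrict the result to a time
slice. This gives $(\dot u+u\cdot\nabla u+\nabla H)\cdot dx$. In the coordinates $y$ the
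vector field is $\partial_\tau+(q/n)\cdot\nabla_y$, and the same operation gives
$(\dot a-\nabla b+(\cu a)q^\perp/n)\cdot dy$, which vanishes.
\end{proof}

We call a pair $(n,q)$ \emph{conserved} if $\dot n+\dv q=0$. For the pair in \eqref{defs}
we write $n=J_X+\tilde n$ and $q=-A_X\dot X+\tilde q$, where
\begin{equation}\label{tilde}
\tilde n=(\rho-1)J_X,\qquad \tilde q=G_Xa+(\rho-1)A_X(U-\dot X).
\end{equation}
By \eqref{piola}, $(n,q)$ is conserved if and only if $(\tilde n,\tilde q)$ is.

Next we choose coordinates that follow $Z$. Fix $d>0$ with $|Z_i(t)-Z_j(t)|\ge8d$ for
$i\ne j$ and $t\in[0,T]$. Let $\chi_i\in C_c^\infty(B(Z_i(0),2d))$ be real and equal to $1$
on $B(Z_i(0),d)$.

\begin{lem}\label{Lcoord}
There are an open rectangle $\NN\subset\C$, symmetric about $\R$ and containing $[0,T]$,
and a smooth map $\Phi:\overline\NN\times\R^2\to\C^2$ with the following properties. The
functions $Z$, $F(Z)$ and $\Phi$ are holomorphic in $t$ near $\overline\NN$ and real for
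real $t$, and:
\begin{itemize}
\item[(i)] $\Phi(t,y)=y-Z_i(0)+Z_i(t)$ on $B(Z_i(0),d)$, and $\Phi(t,y)=y$ outside a fixed
ball;
\item[(ii)] $\Phi(t,\cdot)$ is a uniformly bi-Lipschitz diffeomorphism for $t\in[0,T]$;
\item[(iii)] $|(\Phi(t,y)-Z_i(t))\cdot(\Phi(t,y)-Z_i(t))|\ge c|y-Z_i(0)|^2$;
\item[(iv)] for some $c_0,C_0>0$, the coefficients $J=J_\Phi$ and $G=G_\Phi$ satisfy
\[
\re J\ge2c_0,\qquad \re G\ge2c_0,\qquad |\im J|+|\im G|\le C_0|\im t| .
\]
\end{itemize}
\end{lem}

\begin{proof}
The curve $Z$ is analytic because $F$ is. Take a smooth vector field that equals $dZ_i/dt$
on $B(Z_i(t),3d)$ and vanishes outside the discs $B(Z_i(t),4d)$. Let $\Phi^0$ be its flow.
The function
\[
\Phi^0(t,y)-y-\sum_i\chi_i(y)(Z_i(t)-Z_i(0))
\]
vanishes on each $B(Z_i(0),d)$ and for large $|y|$. Replace it by its Bernstein polynomial
in $t\in[0,T]$ of high degree. This defines a map $\Phi$ satisfying (i), which is as close
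to $\Phi^0$ in $C^0_tC^1_y$ as we wish. Thus (ii) holds.

For $t\in\NN$, the matrix $\nabla\Phi(t,\cdot)$ is uniformly close to
$\nabla\Phi(t_0,\cdot)$ for some $t_0\in[0,T]$, provided $\NN$ is small. Since
$Z_i(t)=\Phi(t,Z_i(0))$, this gives (iii) and the lower bounds in (iv). The last bound
holds because $J$ and $G$ are real for real $t$.
\end{proof}

We now define the time domain. For a small $\sigma_1>0$ let
\[
l(\sigma)=\frac{c_0}{C_0}\log\frac{\sigma_1+\sigma_0}{|\sigma|+\sigma_0},\qquad
|\sigma|\le\sigma_1,
\]
where $\sigma_0>0$ is determined by $l(0)=T/2+\sigma_1$. Set
\[
D=\{t:\ |\im t|<\sigma_1,\ |\re t-T/2|<l(\im t)\}.
\]
We fix $\sigma_1$ so small that $\overline D\subset\NN$. The domain $D$ is star-shaped,
contains $[0,T]$, and does not depend on $M$ or $\delta$. Its boundary consists of the two
arcs $t(\sigma)=T/2\pm l(\sigma)+\ii\sigma$, which join the tips
$t_-=T/2-\ii\sigma_1$ and $t_+=T/2+\ii\sigma_1$. On both arcs $t'=dt/d\sigma$ satisfies
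\begin{equation}\label{arc}
\im t'=1,\qquad |t'|\le\Lambda,\qquad C_0|\sigma|\,|\re t'|\le c_0,
\end{equation}
for a fixed number $\Lambda$.

For a complex Hilbert space $E$, let $\HH(E)$ be the completion of the $E$-valued
polynomials in $t$ in the norm
\[
\|f\|_{\HH(E)}=\sup_D\|f\|_E+\|\partial_tf\|_{L^2(\partial D;E)} .
\]
Its elements are continuous on $\overline D$ and holomorphic in $D$. By Runge's theorem it
contains all functions holomorphic near $\overline D$. By the maximum principle its norm is
equivalent to that of $H^1(\partial D;E)$, with constants independent of $E$. Thus $\HH(E)$
is the Hilbert tensor product $\HH(\C)\otimes E$, and Plancherel's theorem may be applied
in the space variables. Differential equations in $t$ are understood to hold in $D$.

\begin{lem}\label{Lcomp}
Let $\mathcal F$ be a holomorphic map from $\NN\times\prod_j\{\|f_j\|_{E_j}<2R_j\}$, a
finite product, to $E$, with $\|\mathcal F\|_E\le R$. Then
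$(f_j)\mapsto\mathcal F(t,(f_j(t)))$ is holomorphic from
$\prod_j\{\|f_j\|_{\HH(E_j)}<R_j\}$ to $\HH(E)$. It is bounded by $CR$, with $C$
independent of the spaces and the radii.
\end{lem}

\begin{proof}
By scaling we may take $R=R_j=1$. Cauchy's inequalities bound the first three derivatives
of $\mathcal F$ on $\overline D\times\prod_j\{\|f_j\|\le1\}$. For polynomial $f_j$, the chain
rule gives the stated bound, a Lipschitz bound, and a quadratic bound for the first order
Taylor remainder. These pass to the completion.
\end{proof}

The next lemma uses only the first two properties in \eqref{arc}.

\begin{lem}\label{Lode}
Let $A$ be an operator on $E$ with $\|A\|\le C$, and assume that
$\|e^{-zA}\|\le Ce^{-c|z|}$ on the sector $|z|\le\Lambda\re z$. For each
$\mu\in\R\setminus\{0\}$ there is a linear map $g\mapsto f$ on $\HH(E)$, bounded uniformly
in $\mu$, such that
\[
\partial_tf+\ii\mu A(f-g)=0 .
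\]
\end{lem}

\begin{proof}
Let $t_*=t_+$ if $\mu>0$ and $t_*=t_-$ if $\mu<0$. For polynomial $g$ put
\[
f(t)=g(t)-\int_{t_*}^te^{-\ii\mu(t-\tau)A}\,\partial_tg(\tau)\,d\tau .
\]
This solves the equation. For $t\in\partial D$, integrate along the arc that contains $t$.
By \eqref{arc}, $\ii\mu(t-\tau)$ lies in the sector, so the kernel is bounded by
$Ce^{-c|\mu||\im(t-\tau)|}$. Young's inequality gives
\[
\|f-g\|_{L^\infty(\partial D;E)}+|\mu|\,\|f-g\|_{L^2(\partial D;E)}
\le C\|\partial_tg\|_{L^2(\partial D;E)} .
\]
The equation now bounds $\partial_tf$ in $L^2(\partial D;E)$.
\end{proof}

We can now state the two linear results on which the construction rests. Put
$J_\delta(t,y)=J(t,\delta y)$ and $G_\delta(t,y)=G(t,\delta y)$.

\begin{prop}\label{Pac}
For small $M$ and $\delta$ there is a linear map $(f_0,f)\mapsto(p,w)$ on $\HH(Y)$, with
$f_0,p$ scalar and $f,w$ vector valued, such that
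\begin{equation}\label{ac}
M\delta^2\partial_t(J_\delta p-f_0)=\dv(G_\delta w-f),\qquad M\dot w=\nabla p,\qquad
\cu w=0,
\end{equation}
and $\|(p,w)\|_{\HH(Y)}\le C\|(f_0,f)\|_{\HH(Y)}$.
\end{prop}

For a function $\xi$ on the annulus $\An=\{r\in I\}$, define
\[
\psi[\xi]=-\frac1{2\pi}\log|\cdot|*(W'\xi),\qquad \LL\xi=\Omega\xi+\frac1r\psi[\xi].
\]
Since $W'$ is supported in $[r_0,1]$, the operator $\LL$ is bounded on each $H^j(\An)$.

\begin{prop}\label{Pcore}
For each $i$ there is a linear map $g\mapsto(\tilde\xi,\lambda)$ from $\HH(H^{s+1}(\An))$ to
$\HH(H^{s+1}(\An))\times\HH(\C^2)$ such that
\begin{equation}\label{core}
\delta^2\partial_t\tilde\xi+\partial_\theta(\gamma_i\LL\tilde\xi+g)+\lambda\cdot e_r=0,
\qquad\int_0^{2\pi}\tilde\xi\,d\theta=0,
\end{equation}
and
\[
\|\tilde\xi\|_{\HH(H^{s+1})}+\|\delta^2\partial_t\tilde\xi\|_{\HH(H^s)}
+\|\lambda\|_{\HH(\C^2)}\le C\|g\|_{\HH(H^{s+1})} .
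\]
\end{prop}

The equations \eqref{ac} and \eqref{core} are invariant under the conjugation
$f(t)\mapsto\overline{f(\bar t)}$. We average each solution operator with its conjugate.
After this step both operators preserve the class of functions that are real for real $t$.

\section{Uniform estimates}

We first prove Propositions \ref{Pac} and \ref{Pcore}. We then estimate the error of a
superposition of circular vortices, and finally the nonlinear terms.

\subsection{Estimates on the acoustic system}

\begin{proof}[Proof of Proposition \ref{Pac}]
We take $\delta y$ as the space variable. Then \eqref{ac} reads
\begin{equation}\label{ac2}
\ep\partial_t(Jp-f_0)=\dv(Gw-f),\qquad \ep\partial_tw=\nabla p,\qquad \cu w=0 .
\end{equation}
Up to a factor, the norm of $Y$ becomes
$\|f\|_{Y_\delta}=\|f\|_{\dot H^\nu}+\delta^{s-\nu}\|f\|_{\dot H^s}$.

\emph{Step 1: the case $J=1$, $G=\mathrm{Id}$.}
Write $\hat w(k)=\ii k|k|^{-1}w_\parallel$ and
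$f_\parallel=-\ii|k|^{-1}k\cdot\hat f$. For $c_\pm=\hat p-\hat f_0\pm\ii w_\parallel$, the
system becomes
\[
\partial_tc_\pm=\pm\ii\frac{|k|}\ep\big(c_\pm+\hat f_0\mp\ii f_\parallel\big).
\]
Apply Lemma \ref{Lode} with $A=1$ for each $k\ne0$. By Plancherel's theorem, the resulting
solution operator is bounded on $\HH(Y_\delta)$ uniformly in $\ep$ and $\delta$.

\emph{Step 2: variable coefficients, with $(f_0,f)\in\HH(L^2)$ and $f_0(t_\pm)=0$.}
By density we may assume that the data are polynomials in $t$. Let $\Pi$ be the Fourier
projection onto $1/L\le|k|\le L$. We look for $\varphi(t)\in\Pi L^2$ such that
\begin{equation}\label{gal}
\ep\partial_t\Pi(Jp-f_0)=\Pi\dv(Gw-f),\qquad p=\ep\partial_t\varphi,\qquad
w=\nabla\varphi .
\end{equation}
For a solution along either arc, differentiation of $\ep\langle Jp-f_0,\varphi\rangle$ in
$\sigma$ gives
\begin{equation}\label{energy}
\int_{-\sigma_1}^{\sigma_1}\Big(t'\langle Gw-f,w\rangle
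-\overline{t'}\langle Jp-f_0,p\rangle\Big)d\sigma
=-\ep\langle Jp-f_0,\varphi\rangle\Big|_{t_-}^{t_+}.
\end{equation}
The matrix $G$ is symmetric. Hence Lemma \ref{Lcoord}(iv) and \eqref{arc} imply
\begin{align}
&\im\big(t'\langle Gw,w\rangle-\overline{t'}\langle Jp,p\rangle\big)\nonumber\\
&\quad=\langle(\re G+\re t'\im G)w,w\rangle+\langle(\re J-\re t'\im J)p,p\rangle\nonumber\\
&\quad\ge c_0\big(\|w\|_{L^2}^2+\|p\|_{L^2}^2\big).\label{coer}
\end{align}
This is where the shape of $D$ is used. Therefore any solution of \eqref{gal} near
$\overline D$ satisfies
\begin{equation}\label{L2}
\|(p,w)\|_{L^2(\partial D;L^2)}\le C\|(f_0,f)\|_{L^2(\partial D;L^2)},
\end{equation}
provided that $p=f_0=0$ at the tips, or that $\varphi=0$ at the tips.

To construct a solution, fix one arc and put $p=\ep\partial_\sigma\varphi/t'$ and
$w=\nabla\varphi$ on it. On $\Pi L^2$ we have $\|\varphi\|_{L^2}\le L\|w\|_{L^2}$. By
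\eqref{coer} and the Lax--Milgram theorem, there is a unique
$\varphi\in H^1((-\sigma_1,\sigma_1);\Pi L^2)$ such that
\[
\int_{-\sigma_1}^{\sigma_1}\Big(t'\langle Gw-f,\nabla\tilde\varphi\rangle
-\ep\langle Jp-f_0,\partial_\sigma\tilde\varphi\rangle\Big)d\sigma=0
\]
for all $\tilde\varphi$ in the same space. It solves \eqref{gal} along the arc, and
$\Pi(Jp-f_0)=0$ at the tips. Since $\re J\ge2c_0$, the operator $\Pi J\Pi$ is invertible on
$\Pi L^2$ for all $t\in\NN$. In particular $p(t_\pm)=0$. Moreover, \eqref{gal} is a linear
ordinary differential equation for $(\varphi,\Pi(Jp-f_0))$ whose coefficients are bounded
operators, holomorphic in $\NN$. Hence $\varphi$ extends to a holomorphic solution in
$\NN$, and \eqref{L2} applies to it.

We now differentiate \eqref{gal}. If $\partial^j$ is a space derivative of order $j\le s$,
then $\partial^j\varphi$ solves \eqref{gal} with data
\[
\partial^jf_0-[\partial^j,J]p,\qquad \partial^jf-[\partial^j,G]w .
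\]
The first of these vanishes at the tips, and so does $\partial^jp$. By induction on $j$,
\eqref{L2} holds with $H^j$ in place of $L^2(\R^2)$.

Next, $\partial_t\varphi$ solves \eqref{gal} with data
$\partial_tf_0-(\partial_tJ)p$ and $\partial_tf-(\partial_tG)w$. Since
$\partial_t\varphi=p/\ep$, this function and its space derivatives vanish at the tips. So
\eqref{L2} applies again, now with the second boundary condition. We conclude that
\begin{equation}\label{Hj}
\|(p,w)\|_{\HH(H^j)}\le C\|(f_0,f)\|_{\HH(H^j)},\qquad j=0,1,\dots,s,
\end{equation}
uniformly in $L$ and $\ep$.

Let $L\to\infty$ along a sequence for which the solution operators converge in the weak
operator topology. The limit operator solves \eqref{ac2} and satisfies \eqref{Hj}. On the
Fourier side, the spaces in \eqref{Hj} are weighted $L^2$ spaces with values in a fixed
Hilbert space. This remains true under the condition $f_0(t_\pm)=0$. By interpolation,
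\eqref{Hj} also holds for $j=\nu$.

\emph{Step 3: the general case.}
Let $(p^1,w^1)$ be given by Step 1, and put $g_0=(1-J)p^1$ and $g=(\mathrm{Id}-G)w^1$.
These functions are supported in a fixed ball. By Lemma \ref{LY}(iii),
\[
\|(g_0,g)\|_{\HH(H^\nu)}+\delta^{s-\nu}\|(g_0,g)\|_{\HH(H^s)}
\le C\|(f_0,f)\|_{\HH(Y_\delta)} .
\]
Let $g_*$ be the affine function of $t$ that equals $g_0$ at $t_\pm$. Let $(p^2,w^2)$ be
given by Step 2 with data $(g_0-g_*,g)$. Then $(p^1+p^2,w^1+w^2)$ obeys the required bound,
and it solves \eqref{ac2} with $f$ replaced by $f+\ep\nabla\Delta^{-1}\partial_tg_*$.

The function $\partial_tg_*$ is independent of $t$ and is supported in a fixed ball. As in
Lemma \ref{LY}(ii), the added term is at most $C\ep\|(f_0,f)\|_{\HH(Y_\delta)}$ in
$\HH(Y_\delta)$. For small $\ep$ it is removed by a Neumann series.
\end{proof}

\subsection{Estimates on the core operator}

\begin{proof}[Proof of Proposition \ref{Pcore}]
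On the angular mode $e^{\ii m\theta}$, $m\ne0$, the operator $\LL$ acts as
$\LL_m=\Omega-\KK_m$, where
\[
\KK_m\xi(r)=\frac1{2|m|r}\int_I\Big(\frac{\min(r,r')}{\max(r,r')}\Big)^{|m|}
|W'(r')|\,\xi(r')\,r'dr' .
\]
An integration by parts shows that $\KK_11=\Omega$. Let $d\varpi=|W'|r^2dr$. Then
\[
\int\KK_m\xi\,\bar\xi\,d\varpi=\iint k_m(r,r')\,\xi(r')\bar\xi(r)\,dr\,dr' ,
\]
where $k_m$ is symmetric and $0\le k_m\le k_1/|m|$. Also $k_1(r,r')>0$ when
$W'(r)W'(r')\ne0$. Using $\KK_11=\Omega$, we find that the quadratic form of $\LL_m$ is
real and that
\begin{equation}\label{forms}
\begin{aligned}
\int\LL_{\pm1}\xi\,\bar\xi\,d\varpi&=\frac12\iint k_1(r,r')\,|\xi(r)-\xi(r')|^2dr\,dr',\\
\int\LL_m\xi\,\bar\xi\,d\varpi&\ge\Big(1-\frac1{|m|}\Big)\int\Omega|\xi|^2d\varpi .
\end{aligned}
\end{equation}

Fix $0\le j\le s+1$. The operator $\KK_m$ is compact on $H^j(I)$. In the variable
$\log r$, the function $r\KK_m\xi$ is the convolution of $|W'|r^2\xi$ with
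$e^{-|m||\cdot|}/(2|m|)$. Hence the norm of $\KK_m$ on $H^j(I)$ is $O(m^{-2})$.

By the Fredholm alternative, every spectral point of $\LL_m$ outside the interval
$\Omega(\overline I)\subset(0,\infty)$ is an eigenvalue. Its eigenfunction cannot vanish
$\varpi$-almost everywhere, since then $\KK_m\xi=0$ and hence $\xi=0$. By \eqref{forms},
such an eigenvalue is real and non-negative, and it is at least
$\frac12\min_{\overline I}\Omega$ when $|m|\ge2$. If $\LL_{\pm1}\xi=0$, then $\xi$ is
constant $\varpi$-almost everywhere. The identity $\Omega\xi=\KK_1\xi$ then shows that
$\xi$ is constant on $I$.

Let $E_m=H^j(I)$ for $|m|\ge2$, and let
$E_{\pm1}=\{\xi\in H^j(I):\int\xi\,d\varpi=0\}$. The latter space is invariant under
$\LL_{\pm1}$ and is complementary to the constants. We have shown that the spectrum of
$\LL_m$ on $E_m$ lies in a compact interval of $(0,\infty)$ which contains
$\Omega(\overline I)$ and does not depend on $m$.

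Surround this interval by a contour so close to it that $\re(z\tau)\ge c|z|$ for $\tau$ on
the contour and $|z|\le\Lambda\re z$. On the contour, the resolvents of $\LL_m$ are bounded
uniformly in $m$. Indeed, $\|\KK_m\|\to0$, so only finitely many $m$ escape a Neumann
series. The holomorphic functional calculus gives
\[
\|\LL_m^{-1}\|_{E_m\to E_m}\le C,\qquad
\|e^{-z\LL_m}\|_{E_m\to E_m}\le Ce^{-c|z|}\quad\text{for }|z|\le\Lambda\re z .
\]

Now let $g=\sum g_me^{\ii m\theta}$, and let $c_{\pm1}(t)$ be the $\varpi$-averages of
$g_{\pm1}$. Define $\lambda$ by
\[
\lambda\cdot e_r=-\partial_\theta(c_1e^{\ii\theta}+c_{-1}e^{-\ii\theta}),
\]
and replace $g_{\pm1}$ by $g_{\pm1}-c_{\pm1}$. Then \eqref{core} is equivalent to
$\tilde\xi_0=0$ and
\[
\partial_t\tilde\xi_m+\ii\frac{\gamma_im}{\delta^2}\LL_m
\big(\tilde\xi_m+\gamma_i^{-1}\LL_m^{-1}g_m\big)=0,\qquad m\ne0 .
\]
Lemma \ref{Lode} provides solutions, given by the same formula for every $j$, with
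$\|\tilde\xi_m\|_{\HH(H^j(I))}\le C\|g_m\|_{\HH(H^j(I))}$. Square this, multiply by
$m^{2(s+1-j)}$, and sum over $m$ and $j$. We obtain the bound for $\tilde\xi$. The bound
for $\delta^2\partial_t\tilde\xi$ follows from \eqref{core}.
\end{proof}

\subsection{Estimates on the superposition of circular vortices}

The centers will be $z=Z+\zeta$, where
\begin{equation}\label{centers}
\delta\,\partial_tz_i=V_i:=\delta F_i(z)+\lambda_i,\qquad z(0)=Z(0),
\end{equation}
and $\lambda=(\lambda_i)\in\HH(\C^{2N})$ is an unknown. Equivalently,
\[
\zeta=\int_0^t\big(F(Z+\zeta)-F(Z)+\lambda/\delta\big)\,d\tau .
\]
The linearization at $\zeta=0$ is an injective compact perturbation of the identity on
$\HH(\C^{2N})$. By the implicit function theorem, $\zeta$ is a holomorphic function of
$\lambda$ in the ball $\|\lambda\|_\HH<\eta$, and
\begin{equation}\label{zeta}
\|\zeta\|_\HH<C_1\delta^\nu
\end{equation}
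for a fixed constant $C_1$.

All remaining estimates of this section are pointwise in time. We regard
\begin{equation}\label{par1}
t\in\NN,\qquad |\zeta|<2C_1\delta^\nu,\qquad |\lambda|<2\eta
\end{equation}
as independent complex parameters. A time derivative of $z$ is always replaced by its value
from \eqref{centers}. Define
\[
X^0(t,y)=\frac1\delta\Big(\Phi(t,\delta y)+\sum_i\chi_i(\delta y)\zeta_i\Big),\qquad
x_j=X^0-\frac{z_j}\delta .
\]
For $|y-y_j|\le d/\delta$ we have $x_j=y-y_j$ and $\dot X^0=V_j$. By Lemma \ref{Lcoord},
\[
|x_j\cdot x_j|\ge c|y-y_j|^2,\qquad |\nabla^kx_j|\le C|y-y_j|^{1-k}.
\]
Below, $v_j$, $H_j$, $\rho_j$ and $b_j$ stand for these functions evaluated at $x_j$. Where
$|y-y_j|>1$ we use the analytic formulas \eqref{outside}, which make sense for complex
$x_j$. The functions $\omega_j$ and $Q_j$ are centered at $y_j$. For $k\le s$,
\begin{equation}\label{decay}
\begin{gathered}
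|\nabla^kv_j|\le C(1+|y-y_j|)^{-1-k},\\
|\nabla^kH_j|+M^{-2}|\nabla^k(\rho_j-1)|\le C(1+|y-y_j|)^{-2-k}.
\end{gathered}
\end{equation}

Put
\[
U^0=\sum_jv_j,\qquad a^0=(\nabla X^0)^\top U^0,\qquad b^0=\sum_j(v_j\cdot\dot x_j+b_j).
\]
Near its own core the $j$th term of $a^0$ is stationary. Elsewhere the $j$th terms of
$a^0$ and $b^0$ are the components of the pull-back of the closed form
$\gamma_jK(x)\cdot dx$. Hence, along solutions of \eqref{centers},
\begin{equation}\label{closed}
\cu a^0=\sum_j\omega_j,\qquad \dot a^0-\nabla b^0=-\sum_j\omega_jv_j^\perp .
\end{equation}
Let $H^0$, $\rho^0$ and $\tilde q^0$ be associated with $(X^0,a^0,b^0)$ by \eqref{defs} and
\eqref{tilde}. We compare them with
\begin{gather*}
\rho^*=1+\sum_j(\rho_j-1),\qquad \tilde n^*=(\rho^*-1)J_{X^0},\\
\tilde q^*=A_{X^0}\sum_j\big(\rho_jv_j-(\rho_j-1)\dot x_j\big).
\end{gather*}
Each circular vortex has a divergence free mass flux. By \eqref{piola} and the chain rule,
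the pair $(\tilde n^*,\tilde q^*)$ is therefore conserved along solutions of
\eqref{centers}.

\begin{lem}\label{Lsup}
In the range \eqref{par1},
\[
\|(U^0,a^0,H^0)\|_Y\le C,\qquad
\|\rho^0-\rho^*\|_Y+\|\tilde q^0-\tilde q^*\|_Y\le CM^2\eta .
\]
Moreover, in $H^s(\BB_i)$,
\begin{equation}\label{local}
\begin{gathered}
\rho^*=\rho_i+O(M^2\delta^2),\qquad U^0=v_i+\delta F_i(z)+O(\delta^2),\\
\tilde q^*=\rho_iv_i+\delta F_i(z)+O(\delta^2).
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
On the disc $|y-y_i|\le d/\delta$ we have $x_j=y-y_i+(z_i-z_j)/\delta$. There the function
$\tilde v_i=\sum_{j\ne i}v_j-\delta F_i(z)$ vanishes at $y_i$, and its derivatives of order
$k\ge1$ are $O(\delta^{1+k})$. Hence
\begin{equation}\label{strain}
|\nabla^k\tilde v_i|\le C\delta^2\ell^{1-k}\qquad\text{for }|y-y_i|\le d/\delta,\quad
0\le k\le s .
\end{equation}
Together with \eqref{decay}, this proves \eqref{local}.

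Since $\dot X^0-\dot x_j=V_j$, the definition of $H^0$ gives
\[
H^0=\sum_jH_j+\sum_jv_j\cdot\lambda_j+\mathcal E,\qquad
\mathcal E=\delta\sum_jv_j\cdot F_j(z)-\sum_{j<j'}v_j\cdot v_{j'} .
\]
On the $i$th disc, the terms of $\mathcal E$ that contain $v_i$ add up to
$-v_i\cdot\tilde v_i$. The others are products of two factors of size $\delta$. Outside all
the discs we have $\ell\ge d/\delta$ and $|\nabla^k\mathcal E|\le C\delta\ell^{-1-k}$. Thus
$\mathcal E$ satisfies \eqref{class}. By Lemma \ref{LY}, the first assertion follows, and
\[
\Big\|\rho^0-\varrho\Big(M^2\sum_jH_j\Big)\Big\|_Y\le CM^2\eta .
\]
The function $M^{-2}\big(\varrho(M^2\sum_jH_j)-\rho^*\big)$ also satisfies \eqref{class}.
Indeed, on the $i$th disc Taylor's formula writes it as a sum of terms with a factor $H_j$,
$j\ne i$. Outside the discs its $k$th derivatives are $O(\ell^{-2-k})$. This proves the
bound for $\rho^0-\rho^*$.

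Finally,
\[
\tilde q^0-\tilde q^*=A_{X^0}\Big((\rho^0-\rho^*)(U^0-\dot X^0)
+\sum_j(\rho_j-1)(\tilde v_j-\lambda_j)\Big).
\]
By \eqref{decay} and \eqref{strain}, each $M^{-2}(\rho_j-1)\tilde v_j$ satisfies
\eqref{class}. The factors $A_{X^0}$ and $\dot X^0$ are bounded multipliers of $Y$ by Lemma
\ref{LY}(iii). This completes the proof.
\end{proof}

\subsection{Estimates on the nonlinear terms}

Fix a real function $\chi\in C_c^\infty(I)$ with $\chi=1$ on $[r_0,1]$. Given functions
$\xi_i$ on $\An_i$, we deform the cores radially by
\[
X=X^0+\sum_i\Xi_i,\qquad \Xi_i=\Big(\sqrt{r^2+2r\chi\xi_i}-r\Big)e_r .
\]
The linear part of $\Xi_i$ is $S_i=\chi\xi_ie_r$. A computation in polar coordinates gives
the exact formulas
\begin{equation}\label{exact}
J_X=1+\dv S_i,\qquad A_X\dot X=\dot S_i+A_XV_i\qquad\text{on }\BB_i .
\end{equation}
Define
\[
a^1=\sum_i\gamma_i\big(\nabla^\perp\psi[\xi_i]+WS_i^\perp\big),\qquad
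\Psi_i=\gamma_i\big(\psi[\xi_i]+r\Omega\chi\xi_i\big),\qquad \Psi=\sum_i\Psi_i .
\]
Since $\chi W'=W'$, we have
\begin{equation}\label{curla1}
\cu a^1=\sum_i\gamma_iW\dv S_i .
\end{equation}
For $S=\varsigma e_r$ one computes
\[
(\dv S-\nabla S-\nabla S^\top)e_\theta
=(\partial_r\varsigma-\varsigma/r)e_\theta-r^{-1}\partial_\theta\varsigma\,e_r .
\]
Combining this with $W=(r\Omega)'+\Omega$, we obtain
\begin{equation}\label{lie}
a^1+\sum_i\gamma_i(\dv S_i-\nabla S_i-\nabla S_i^\top)v=\nabla^\perp\Psi .
\end{equation}

We look for a solution of \eqref{pulled} of the form
\begin{equation}\label{ansatz}
a=a^0+a^1+w+\alpha,\qquad b=b^0+\frac{p+\beta}M,\qquad Q=\sum_iQ_i .
\end{equation}
Here $(p,w)$ is the acoustic part. The pair $(\alpha,\beta)$ will correct the last two
equations of \eqref{pulled}. With $n$, $q$, $\tilde n$ and $\tilde q$ given by \eqref{defs}
and \eqref{tilde}, we define $f_0$ and $f$ by
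\begin{equation}\label{ff}
\tilde n=\tilde n^*-M(J_\delta p-f_0),\qquad
\tilde q=\tilde q^*+\nabla^\perp\Psi+G_\delta w-f .
\end{equation}
We also put
\begin{equation}\label{ab}
\begin{gathered}
\alpha^\sharp=K*\big(Qn-\cu(a^0+a^1)\big),\qquad
\beta^\sharp=M\Delta^{-1}\dv\mathcal R,\\
\mathcal R=Qq^\perp-\sum_i\omega_iv_i^\perp+\sum_i\gamma_iW\dot S_i^\perp .
\end{gathered}
\end{equation}
In the next lemma $\dot\xi=(\dot\xi_i)$ is treated as one more independent variable.

\begin{lem}\label{Lnl}
Let $0<\kappa\le1$. Assume \eqref{par1} and
\[
\|(p,w)\|_Y<2\eta,\quad \|\xi\|_{H^{s+1}}<2\eta,\quad \|\dot\xi\|_{H^s}<2\eta,\quad
\|(\alpha,\beta)\|_Y<2\kappa\eta .
\]
Then $f_0$, $f$, $\alpha^\sharp$ and $\beta^\sharp$ are holomorphic $Y$-valued functions of
all these variables. With $C$ independent of $\kappa$,
\begin{gather}
\|U-U^0\|_Y\le C\eta,\qquad \|\rho-\rho^*\|_Y\le CM\eta,\label{nl1}\\
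\|(f_0,f)\|_Y\le C(\kappa+\Theta)\eta,\qquad
\|(\alpha^\sharp,\beta^\sharp)\|_Y\le CM\eta .\label{nl2}
\end{gather}
\end{lem}

\begin{proof}
The functions of the previous subsection are holomorphic in the parameters for each fixed
$y$. They are bounded in $Y$ or as multipliers of $Y$, and hence they are holomorphic in
the corresponding norm. Everything else is obtained by bounded linear maps, products and
convergent power series. This proves holomorphy.

Below, $O(\cdot)$ refers to the norm of $Y$. The functions $\Xi_i$ are supported in
$\An_i$, and
\[
\nabla\Xi_i=\nabla S_i+O(\eta^2),\qquad \nabla S_i=O(\eta),\qquad \dot\Xi_i=O(\eta).
\]
By Lemma \ref{LY}(ii), $a^1=O(\eta)$. Hence $U-U^0=O(\eta)$ and
$H-H^0=-(p+\beta)/M+O(\eta)$. Since $\varrho'(0)=1$, it follows that
\begin{equation}\label{rho}
\rho=\rho^0-M(p+\beta)+O(M^2\eta).
\end{equation}
With Lemma \ref{Lsup} this proves \eqref{nl1}.

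By Lemma \ref{LY}(iii), $J_{X^0}-J_\delta$ and $G_{X^0}-G_\delta$ are multipliers of norm
at most $C\delta^\nu$. Also $J_X-J_{X^0}=O(\eta)$. From \eqref{rho} and Lemma \ref{Lsup} we
get
\[
\tilde n-\tilde n^*=(\rho-\rho^*)J_X+(\rho^*-1)(J_X-J_{X^0})
=-MJ_\delta p+O\big(M(\kappa+\Theta)\eta\big).
\]
This is the bound for $f_0$.

Next, \eqref{tilde}, \eqref{rho} and Lemma \ref{Lsup} give
\[
\tilde q-\tilde q^*=(G_X-G_{X^0})a^0+G_X(a^1+w+\alpha)+O(M\eta).
\]
On $\BB_i$ we have $\nabla X^0=\mathrm{Id}$, and $a^0-\gamma_iv$ has $H^s$ norm at most
$C(M^2+\delta)$. The first term on the right is therefore
\[
\sum_i\gamma_i(\dv S_i-\nabla S_i-\nabla S_i^\top)v+O(\Theta\eta).
\]
The second term is $G_\delta a^1+G_\delta w+O((\kappa+\Theta)\eta)$. The matrix
$G_\delta-\mathrm{Id}$ is supported where $d/\delta\le\ell\le C/\delta$, and there
$|\nabla^ka^1|\le C\eta\delta^{1+k}$. By Lemma \ref{LY}(iv),
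$(G_\delta-\mathrm{Id})a^1=O(\delta^\nu\eta)$. The bound for $f$ now follows from
\eqref{lie}.

It remains to treat \eqref{ab}, whose sources are supported in the discs $\BB_i$. By
\eqref{closed}, \eqref{exact} and \eqref{curla1}, on $\BB_i$ we have
\[
Qn-\cu(a^0+a^1)=Q_i(\rho-\rho_i)J_X+(\omega_i-\gamma_iW)\dv S_i .
\]
By \eqref{local}, \eqref{nl1} and Lemma \ref{Lcirc}, this has $H^s$ norm at most $CM\eta$.
The same bounds and \eqref{centers} show that $U-\dot X-v_i$, and hence $q-\rho_iv_i$, has
norm at most $C\eta$ in $H^s(\BB_i)$. Thus $\|\mathcal R\|_{H^s}\le C\eta$. Lemma
\ref{LY}(ii) completes the proof.
\end{proof}

\section{Construction of the solution and point vortex limit}

We combine the estimates of Section 3 in a fixed point argument.

\begin{proof}[Proof of Theorem \ref{main}]
Consider the Banach space of all $\UU=(p,w,\alpha,\beta,\xi,\lambda)$ with the norm
\[
\|\UU\|=\max\Big\{\|(p,w)\|_{\HH(Y)},\ \frac1\kappa\|(\alpha,\beta)\|_{\HH(Y)},\
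\|\xi\|_{\HH(H^{s+1})},\ \|\dot\xi\|_{\HH(H^s)},\ \|\lambda\|_\HH\Big\}.
\]
From now on $\dot\xi=\delta^2\partial_t\xi$, and $\zeta$ is determined by $\lambda$ through
\eqref{centers}.

\emph{Step 1: definition of the map $\UU\mapsto\UU^\sharp$.}
Let $\|\UU\|<\eta$. By Lemmas \ref{Lcomp} and \ref{Lnl}, the functions $f_0$, $f$,
$\alpha^\sharp$ and $\beta^\sharp$ depend holomorphically on $\UU$, and they satisfy
\eqref{nl2} in the norm of $\HH(Y)$. Let $(p^\sharp,w^\sharp)$ be the solution given by
Proposition \ref{Pac} with data $(f_0,f)$. On $\BB_i$ define
\begin{align*}
n_i^\flat&=\tilde n^*-(\rho_i-1)-M(J_\delta p^\sharp-f_0),\\
q_i^\flat&=\tilde q^*-\rho_iv_i-\delta F_i(z)+(\mathrm{Id}-A_X)V_i
+\nabla^\perp(\Psi-\Psi_i)+G_\delta w^\sharp-f .
\end{align*}
This pair is conserved. Indeed, $(\tilde n^*,\tilde q^*)$ is conserved, and the terms with
$p^\sharp$, $w^\sharp$, $f_0$ and $f$ cancel by \eqref{ac}. The function $\rho_i$ is
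stationary on $\BB_i$, and the remaining terms of $q_i^\flat$ are divergence free.

In $H^s(\BB_i)$, both $(\mathrm{Id}-A_X)V_i$ and $\nabla^\perp(\Psi-\Psi_i)$ are
$O(\delta\eta)$. Note also that $\delta^2\le\Theta\eta$. By \eqref{local} and Lemma
\ref{Lcomp},
\begin{equation}\label{flat}
\|(n_i^\flat,q_i^\flat)\|_{\HH(H^s(\BB_i))}\le C(\kappa+\Theta)\eta .
\end{equation}

We now use conservation to gain a derivative. Solve $\Delta\phi_i=n_i^\flat$ in $\BB_i$,
with $\phi_i=0$ on the boundary. Then $\Delta\dot\phi_i=-\dv q_i^\flat$, with the same
boundary condition. Hence
\begin{equation}\label{pot}
q_i^\flat=-\nabla\dot\phi_i+\nabla^\perp\Gamma_i
\end{equation}
for a unique function $\Gamma_i$ with mean zero on $\BB_i$. Elliptic regularity and
\eqref{flat} give
\[
\|\phi_i\|_{\HH(H^{s+2})}+\|\dot\phi_i\|_{\HH(H^{s+1})}+\|\Gamma_i\|_{\HH(H^{s+1})}
\le C(\kappa+\Theta)\eta .
\]
Apply Proposition \ref{Pcore} with $g=\Gamma_i/r-\gamma_i\LL\partial_r\phi_i$. Call the
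result $(\tilde\xi_i,\lambda_i^\sharp)$, and set
$\xi_i^\sharp=\tilde\xi_i-\partial_r\phi_i$. On $\An_i$ we then have
\begin{equation}\label{kin}
\begin{gathered}
\delta^2\partial_t(\xi_i^\sharp+\partial_r\phi_i)
+\partial_\theta\Big(\gamma_i\LL\xi_i^\sharp+\frac{\Gamma_i}r\Big)
+\lambda_i^\sharp\cdot e_r=0,\\
\int_0^{2\pi}(\xi_i^\sharp+\partial_r\phi_i)\,d\theta=0 .
\end{gathered}
\end{equation}

\emph{Step 2: the fixed point.}
The map
$\UU\mapsto\UU^\sharp=(p^\sharp,w^\sharp,\alpha^\sharp,\beta^\sharp,\xi^\sharp,\lambda^\sharp)$
is holomorphic on the ball $\|\UU\|<\eta$, and
\[
\|\UU^\sharp\|\le C\Big(\kappa+\Theta+\frac M\kappa\Big)\eta .
\]
We choose first $\kappa$, and then $M_0$ and $\delta_0$, so that the right side is at most
$\eta/4$. By Cauchy's inequality, the derivative of the map has norm at most $1/2$ on the
closed ball of radius $\eta/2$. The iterates starting from $\UU=0$ therefore converge to a
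fixed point. They are real for real $t$, and so is the limit. From now on
$\UU=\UU^\sharp$.

\emph{Step 3: verification of \eqref{pulled}.}
By \eqref{ff} and \eqref{ac}, the pair $(\tilde n,\tilde q)$ is conserved. Hence so is
$(n,q)$. Since $\cu w=0$ and $\alpha=\alpha^\sharp$, we also have $\cu a=Qn$.

By \eqref{centers}, \eqref{exact} and \eqref{ff}, on $\BB_i$ we have
\begin{equation}\label{nq}
n=\rho_i+\dv(S_i+\nabla\phi_i),\qquad
q=\rho_iv_i-\dot S_i-\lambda_i+\nabla^\perp\Psi_i+q_i^\flat .
\end{equation}
For $r_0\le r\le1$ we have $\chi=1$ and $\Psi_i=\gamma_ir\LL\xi_i$. There \eqref{pot} and
\eqref{kin} give
\[
q\cdot e_r=-\dot\xi_i-\partial_r\dot\phi_i-\lambda_i\cdot e_r
-\partial_\theta\Big(\gamma_i\LL\xi_i+\frac{\Gamma_i}r\Big)=0 .
\]
Thus $q\cdot\nabla Q=0$ everywhere, and so
\begin{equation}\label{pv}
Q\dot n+\dv(Qq)=0 .
\end{equation}
Now use \eqref{closed}, \eqref{ansatz}, \eqref{ab} and $M\dot w=\nabla p$. We get
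\[
\dot a-\nabla b+Qq^\perp
=\mathcal R-\nabla\Delta^{-1}\dv\mathcal R
+\sum_i\gamma_i\nabla^\perp\psi[\dot\xi_i]+\dot\alpha .
\]
The field $\mathcal R$ has compact support, so the first two terms equal
$K*\cu\mathcal R$. Moreover $\cu\mathcal R=\dv(Qq)+\sum_i\gamma_i\dv(W\dot S_i)$. The right
side is therefore the convolution of $K$ with
\[
\dv(Qq)+Q\dot n+\sum_i\gamma_i\big(\dv(W\dot S_i)-W'\dot\xi_i-W\dv\dot S_i\big).
\]
The sum vanishes identically, and the rest vanishes by \eqref{pv}. This proves
\eqref{pulled}.

\emph{Step 4: conclusion.}
Let $t\in[0,T]$. The map $X(t,\cdot)$ differs from $\delta^{-1}\Phi(t,\delta\,\cdot)$ by a
map with Lipschitz constant $O(\delta^\nu)$. By Lemma \ref{Lcoord}(ii) it is a
diffeomorphism of $\R^2$. All the functions are analytic in $t$, with $X$ of class
$C^{s-1}$ and $a$, $b$ of class $C^{s-2}$. Lemma \ref{Lpull} gives a $C^{s-2}$ solution of
\eqref{scaled}. In the original units, we obtain a solution of \eqref{euler} whose density,
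velocity and vorticity at the point $x=\delta X(t,y)$ are
\[
\rho(t,y),\qquad \delta^{-1}U(t,y),\qquad \delta^{-2}Q(y)\rho(t,y).
\]

The bound \eqref{m1} follows from \eqref{centers} and \eqref{zeta}. Next,
\[
\frac{x-z_j}\delta=x_j+\sum_i\Xi_i=x_j+O(\eta).
\]
The profiles $v_j$ and $\omega_j$ have bounded gradients, and $\nabla\rho_j=O(M^2)$. Hence
\eqref{m3}, \eqref{m4} and \eqref{m5} follow from \eqref{nl1} and \eqref{local}, since
$\eta/\delta=\delta^\nu$ and $M\eta=\ep\delta^\nu$.

The support of $Q_i$ is mapped into $B(z_i,(1+C\eta)\delta)$. Finally, by \eqref{nq} and the
second identity in \eqref{kin}, the circulation of the $i$th core is
\[
\int_{\BB_i}Q_in\,dy=\int\omega_i\,dy
-\int_{\An_i}Q_i'(r)\,(\xi_i+\partial_r\phi_i)\,dy=\gamma_i .
\]
This gives \eqref{m2} and completes the proof.
\end{proof}

\end{document}
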